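\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb R)}
\newcommand{\e}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Im}

\begin{document}

\title[Slow entropy of translation flows]{Slow entropy of translation flows in almost every direction}
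\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Slow entropy measures the growth of the number of statistically distinct orbits in a system of zero entropy. For translation flows and interval exchanges, its value at the polynomial scale lies between $0$ and $1$, and it is $0$ on a torus. We prove that on every translation surface of genus at least two, the upper and the lower slow entropy both equal $1$ in almost every direction. This value is attained by every finite partition that is not measurable with respect to the natural torus factor of the surface. The result determines the slow entropy of every rational billiard in almost every direction. It also shows that every interval exchange other than a rotation, composed with almost every rotation, has upper and lower slow entropy $1$, which answers both parts of a question of Kanigowski, Katok and Wei.
\end{abstract}

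\maketitle

\section{Introduction}

Slow entropy, due to Katok and Thouvenot \cite{KT97}, is an isomorphism invariant for systems whose Kolmogorov--Sinai entropy vanishes. One codes the orbits of length $R$ by a finite partition $\cP$, and one counts the number $S(\cP,R,\epsilon)$ of Hamming balls of radius $\epsilon$ needed to cover most of the space. At the polynomial scale, the only one considered here, slow entropy is the growth exponent of this number.

The count stays bounded exactly for systems with discrete spectrum \cite{Fer97}. Its growth has been computed for unipotent flows \cite{KVW19} and for some smooth flows on surfaces \cite{Kan18}; see also the survey \cite{KKW20}. Interval exchanges and translation flows have linearly many codings, so that their slow entropy is at most $1$. The difficulty lies in the lower bound: an irrational rotation also has linearly many codings, and yet its slow entropy is $0$. Kanigowski, Katok and Wei asked whether the upper, or the lower, slow entropy of an interval exchange can be equal to $1$ \cite[Question 6.2.2]{KKW20}. Cheng, Ospina, Vinhage and Zhai \cite{COVZ24} obtained the value $1$ for exchanges of three intervals with parameters in a set of Hausdorff dimension $2$.

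Further information comes from weak mixing. It holds for almost every translation flow in higher genus \cite{AF07} and in almost every direction on non-arithmetic Veech surfaces \cite{AD16}. By a theorem of Arana-Herrera, Chaika and Forni \cite{ACF24}, it holds in almost every direction on every surface that has no affine map onto a circle. This makes the count unbounded, but gives no exponent. The quantitative results of \cite{BS21,For22,AFS23} concern typical surfaces or interval exchanges, and give a power saving with an unspecified exponent.

In this paper we find the exponent for every surface. By Theorem \ref{thm:entropy}, if $X$ is any translation surface of genus at least two, then in almost every direction
\[
\lim_{\epsilon\to0}\liminf_{R\to\infty}\frac{\log S(\cP,R,\epsilon)}{\log R}
=\lim_{\epsilon\to0}\limsup_{R\to\infty}\frac{\log S(\cP,R,\epsilon)}{\log R}=1
\]
for every finite partition $\cP$ that does not come from the torus factor of $X$. Weak mixing is not assumed. The main step is Theorem \ref{thm:periods}, which says that the times at which an observable nearly returns to itself are very sparse.

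As an example, take the billiard in the right triangle with smallest angle $\pi/n$. For $n=4$ and $n=6$ it unfolds to a torus, and the count is bounded. For every other $n\geq5$, its slow entropy is $1$ in almost every direction. Results on almost every surface say nothing here, since unfoldings of polygons form a null set.

The proof attaches a Fourier coefficient of the observable to each integral cohomology class of $X$. An almost period forces a definite amount of Fourier mass onto classes that are very close to the tautological plane of the renormalized surface. The mass of such a class is nearly conserved by renormalization, whereas its distance to the plane tends to grow. A drift argument then shows that this concentration occurs only at a small proportion of the scales. We rely on the theory of orbit closures \cite{EM18,EMM15,CE15,Wri14,Fil17}, but we need no large deviation estimate.

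\bigskip
\paragraph*{\bf Plan of the article}
Section \ref{sec:results} contains the definitions and the two main theorems. Section \ref{sec:basic} collects the properties of translation surfaces that we use and introduces the Fourier coefficients. Billiards and interval exchanges are treated in Section \ref{sec:examples}. Section \ref{sec:veech} relates almost periods to cohomology classes, and Section \ref{sec:proofs} proves the main theorems. Some questions are raised in Section \ref{sec:final}.

\section{Slow entropy and almost periods}\label{sec:results}

We define slow entropy and the torus factor in Section \ref{subsec:def}. The results are stated in Section \ref{subsec:main}.

\subsection{Slow entropy and the torus factor}\label{subsec:def}

We write $|\cdot|$ for Lebesgue measure on $\R$, $\|f\|$ for the $L^2$ norm of a function, and $\e(x)=\exp(2\pi ix)$.

Let $(\phi^t)$ be a flow preserving a probability measure $\mu$, and let $\cP$ be a finite measurable partition. The \emph{Hamming distance} at time $R$ is
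\[
d_R(p,q)=\frac1R\bigl|\{0\leq t\leq R:\ \phi^tp\text{ and }\phi^tq\text{ lie in different atoms of }\cP\}\bigr|.
\]
Let $S(\cP,R,\epsilon)$ be the least number of $d_R$-balls of radius $\epsilon$ whose union has measure greater than $1-\epsilon$.

\begin{definition}
The \emph{upper} and \emph{lower slow entropies} of $\cP$ are
\[
\overline h(\cP)=\lim_{\epsilon\to0}\limsup_{R\to\infty}\frac{\log S(\cP,R,\epsilon)}{\log R},\qquad
\underline h(\cP)=\lim_{\epsilon\to0}\liminf_{R\to\infty}\frac{\log S(\cP,R,\epsilon)}{\log R}.
\]
Those of the flow are their suprema over $\cP$. The same definitions, with integer times, apply to a transformation.
\end{definition}

Throughout, $X$ is a compact connected translation surface of genus $g\geq2$, and its area $\mu$ has total mass $1$. We refer to \cite{Yoc10} for background. The \emph{tautological plane} $W\subset H^1(X,\R)$ is spanned by the classes of $dx$ and $dy$. We identify its elements with constant $1$-forms. If $z\in W\cap H^1(X,\Z)$, then
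\begin{equation}\label{eq:character}
\psi_z(p)=\e\Bigl(\int_{p_0}^pz\Bigr)
\end{equation}
does not depend on the path of integration, and it is an eigenfunction of every directional flow.

\begin{definition}
The \emph{torus factor} of $X$ is the $\sigma$-algebra $\cT$ generated, modulo null sets, by the functions \eqref{eq:character}.
\end{definition}

These functions form a group, so their closed span is $L^2(\cT)$.

\begin{rmk}\label{rmk:proper}
The torus factor is never the full $\sigma$-algebra. Indeed, a basis of $W\cap H^1(X,\Z)$ defines a locally affine map from $X$ to a torus of dimension at most $2$, and this map generates $\cT$. In dimension $2$ it is a branched covering, of degree at least $2$ because $g\geq2$. In dimension $0$ or $1$ it is invariant under some directional flow. In both cases a small disc is not in $\cT$.
\end{rmk}

\subsection{Results for arbitrary surfaces}\label{subsec:main}

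The closest earlier results are the following two.

\begin{theorem}[{\cite[Theorem 7.1]{COVZ24}}]
There is a set of length vectors of Hausdorff dimension $2$ for which the exchange of three intervals has slow entropy $1$.
\end{theorem}

\begin{theorem}[\cite{ACF24}]\label{thm:ACF}
If $\cT$ is trivial, the flow on $X$ is weakly mixing in almost every direction.
\end{theorem}

Our first theorem computes the slow entropy.

\begin{theorem}\label{thm:entropy}
Let $X$ be a translation surface of genus at least two. For almost every direction, every finite measurable partition $\cP$ that is not $\cT$-measurable satisfies
\[
\underline h(\cP)=\overline h(\cP)=1.
\]
In particular, the upper and lower slow entropies of the flow equal $1$ in almost every direction.
\end{theorem}

For a directional flow $(\phi^t)$ and $f\in L^2(X,\mu)$, the set of \emph{almost periods} of $f$ is
\[
\Per(f,\epsilon)=\{r\geq0:\ \|f\circ\phi^r-f\|\leq\epsilon\}.
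\]

\begin{theorem}\label{thm:periods}
Let $X$ be a translation surface of genus at least two. Almost every direction has the following property. For every $f\in L^2(X,\mu)\setminus L^2(\cT)$ and every $\eta>0$, there is $\epsilon>0$ such that
\[
\bigl|\Per(f,\epsilon)\cap[0,R]\bigr|\leq R^\eta\quad\text{for all large }R.
\]
\end{theorem}

\begin{rmk}
The exclusion of $\cT$ is necessary in both theorems. On this factor the flow is a linear flow on a torus, so the count is bounded and almost periods have positive density. Almost periods of any eigenfunction have positive density as well. Hence Theorem \ref{thm:periods} contains Theorem \ref{thm:ACF}, which is not used in the proof.
\end{rmk}

\section{Basic properties of translation surfaces}\label{sec:basic}

Section \ref{subsec:renorm} fixes the notation for renormalization. In Section \ref{subsec:closure} we quote three results on orbit closures and deduce that cohomology classes are expanded on average. Section \ref{subsec:rect} deals with decompositions into rectangles. The Fourier coefficients are defined in Section \ref{subsec:fourier}, where Proposition \ref{prop:fourier} shows that they are nearly conserved.

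\subsection{Renormalization and the Hodge norm}\label{subsec:renorm}

For $A\in\SL$, we view $AX$ as the same surface with the same area $\mu$, and with flat coordinates composed with $A$. Functions and cohomology classes on $X$ are thus also defined on $AX$. Put
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]

\begin{notation}\label{not:flow}
For $s\in[0,1)$, let $(\phi^t)$ be the flow of the vector field $(-s,1)$ on $X$, and let
\[
X_n=a_{n\log2}\,u_sX\qquad(n\geq0).
\]
The vertical flow of $X_n$ at time $t$ is $\phi^{2^nt}$. Its horizontal flow at time $t$ is the horizontal flow of $X$ at time $2^{-n}t$.
\end{notation}

A linear change of time does not affect our theorems, and $X$ may be replaced by $\pm u_mX$ with $m\in\Z$. It therefore suffices to prove them for the flows of Notation \ref{not:flow} and almost every $s\in[0,1)$.

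The \emph{Hodge norm} $\|c\|_Y$ of $c\in H^1(Y,\R)$ is the $L^2$ norm of its harmonic representative, which is the least $L^2$ norm of a closed form in $c$. It depends continuously on $Y$, and
\begin{equation}\label{eq:lipschitz}
\|A\|^{-1}\|c\|_Y\leq\|c\|_{AY}\leq\|A\|\,\|c\|_Y\qquad(A\in\SL).
\end{equation}
We write $c=c^W+c^\perp$, where $c^W\in W$ and $c^\perp$ has zero intersection product with $W$. This decomposition is the same on all the surfaces $AX$, and it is orthogonal for each of their Hodge norms. On $W$, the norm $\|\cdot\|_{AX}$ is the Euclidean norm of a covector in the coordinates of $AX$.

For $K\geq1$, let $\cK_K$ be the set of surfaces of area one in the stratum of $X$ whose saddle connections all have length at least $1/K$. It is compact, so its elements are uniformly bi-Lipschitz to finitely many models. Hence there is $C_K$ such that, for $Y\in\cK_K$:
\begin{enumerate}[(K1)]
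\item every nonzero $z\in H^1(Y,\Z)$ satisfies $\|z\|_Y\geq1/C_K$;
\item $|c(\gamma)|\leq C_K\|c\|_Y\operatorname{length}(\gamma)$ for every class $c$ and closed curve $\gamma$;
\item for $R\geq1$, the closed curves of length at most $R$ represent at most $C_KR^{2g}$ homology classes.
\end{enumerate}
From now on, $C_K$ denotes a constant that depends only on $K$ and on the stratum, and that may change from line to line.

The next lemma is a variant of Forni's subharmonicity properties of the Hodge norm \cite{For02}.

\begin{lemma}\label{lem:nodecay}
Let $Y$ be a translation surface and $0\neq c\in H^1(Y,\R)$. The set of $s\in[-1,1]$ such that $\|c\|_{a_tu_sY}\to0$ as $t\to\infty$ has measure zero.
\end{lemma}

\begin{proof}
The complex structure of $a_tu_sY$ is defined by $dx+\zeta\,dy$, where $\zeta=s+ie^{-2t}$, and it varies holomorphically with $\zeta$. Choose a symplectic basis $(A_j,B_j)$ of $H_1(Y,\R)$ on which $c$ vanishes, except that $c(B_1)=1$. The period matrix $Z(\zeta)$ in this basis is holomorphic, and $\Imm Z(\zeta)$ is positive definite. By the Riemann bilinear relations, $\|c\|^2_{a_tu_sY}$ is the $(1,1)$ entry of $(\Imm Z(\zeta))^{-1}$. Therefore
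\[
\|c\|_{a_tu_sY}^{-2}=\min\{v^{\mathsf T}\Imm Z(\zeta)v:\ v\in\R^g,\ v_1=1\}\leq\Imm Z_{11}(\zeta).
\]
The right-hand side is a positive harmonic function on the upper half-plane. By the Poisson representation, its integral over $s\in[-1,1]$ stays bounded as $t\to\infty$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{Orbit closures}\label{subsec:closure}

We use the following three results.

\begin{enumerate}[(A)]
\item (\cite{EM18,EMM15}) The closure $\cM$ of the orbit $\SL X$ is an affine invariant submanifold. It is the support of an ergodic $\SL$-invariant probability measure $\nu$.
\item (\cite[Theorem 1.1]{CE15}) For almost every rotation $r_\theta$, the trajectory $(a_tr_\theta X)_{t\geq0}$ equidistributes with respect to $\nu$.
\item (\cite[Theorem 1.5]{Wri14} and \cite[Section 1]{Fil17}) Let $V$ be the sum of the image of the tangent bundle of $\cM$ in absolute cohomology and of all its Galois conjugates. Then $V$ is a flat subbundle of $H^1$, it is defined over $\mathbb Q$, and it contains $W$. The Kontsevich--Zorich cocycle has no zero Lyapunov exponent on $V$ with respect to $\nu$.
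\end{enumerate}

In (C), tangent spaces are taken without normalizing the area, and we keep the real points of $V$. We regard $V$ as a bundle over the complement $\cM^\circ$ of the self-intersection locus of $\cM$, computed in a finite manifold cover of the stratum. This locus is closed, invariant and $\nu$-null, so $\cM^\circ$ contains the orbit of $X$. Along this orbit, $V$ is a fixed subspace of $H^1(X,\R)$. We fix $\lambda\in(0,1)$ smaller than all the positive exponents of $V$. By Moore's theorem, $a_\ell$ is ergodic for $\nu$ for each $\ell>0$.

\begin{lemma}\label{lem:generic}
For almost every $s$ and for every $\ell>0$, the sequence $(a_{k\ell}u_sX)_{k\geq0}$ equidistributes with respect to $\nu$. In particular, its visits to an open set $\cO\subset\cM$ have lower density at least $\nu(\cO)$.
\end{lemma}

\begin{proof}
Write $u_s=va_{t_0}r_\theta$ with $v$ lower triangular and unipotent. Since $a_tva_{-t}$ tends to the identity, (B) shows that $(a_tu_sX)_{t\geq0}$ equidistributes for almost every $s$. Any weak limit $\nu'$ of the empirical measures of the sequence is then $a_\ell$-invariant and satisfies $\ell^{-1}\int_0^\ell(a_t)_*\nu'\,dt=\nu$. As $\nu$ is ergodic for $a_\ell$, this forces $\nu'=\nu$.
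\end{proof}

\begin{definition}
A surface $Y\in\cM^\circ$ is \emph{$\ell$-expanding} if
\[
\int_0^1\log\frac{\|c\|_{a_\ell u_rY}}{\|c\|_Y}\,dr>\frac{\lambda\ell}2\quad\text{for every nonzero }c\in V(Y).
\]
We denote by $\cO_\ell$ the set of $Y\in\cM^\circ$ such that $u_rY$ is $\ell$-expanding for all $r\in[-1,0]$.
\end{definition}

The compactness argument below is of the kind used in \cite[Section 3]{AF07}.

\begin{proposition}\label{prop:expanding}
The sets $\cO_\ell$ are open, and $\nu(\cO_\ell)\to1$ as $\ell\to\infty$.
\end{proposition}

\begin{proof}
Openness follows from the compactness of $[-1,0]$ and of the unit sphere of $V(Y)$. By Fubini's theorem, $\nu$-almost every $Y$ is such that $u_sY$ is Oseledets regular for almost every $s\in[-1,1]$. We show that such a $Y$ lies in $\cO_\ell$ for all large $\ell$.

Otherwise there are $\ell_j\to\infty$, $r_j\to r$ in $[-1,0]$ and unit vectors $c_j\to c$ in $V(Y)$ such that
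\begin{equation}\label{eq:notexp}
\limsup_{j\to\infty}\int_{r_j}^{r_j+1}\frac1{\ell_j}\log\|c_j\|_{a_{\ell_j}u_sY}\,ds\leq\frac\lambda2.
\end{equation}
By Lemma \ref{lem:nodecay}, for almost every $s$ the class $c$ is not in the stable Oseledets subspace of $u_sY$. There is no zero exponent, so the span of the singular directions of the cocycle with singular values at least $e^{\lambda\ell}$ converges, as $\ell\to\infty$, to the orthogonal complement of that subspace. The projection of $c_j$ to this span is thus bounded away from zero. Hence the integrand in \eqref{eq:notexp} has lower limit at least $\lambda$ for almost every $s$. It is bounded by \eqref{eq:lipschitz}, and Fatou's lemma gives a contradiction.
\end{proof}

\subsection{Decompositions into rectangles}\label{subsec:rect}

We denote by $\phi_Y^t$ and $\sigma_Y^t$ the vertical and horizontal flows of a surface $Y$.

\begin{definition}
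A surface $Y\in\cK_K$ is \emph{$K$-regular} if it contains a horizontal segment $I$ of length at most $K$, divided into intervals $I_j$ of length at least $1/K$, with the following properties.
\begin{enumerate}[(R1)]
\item On the interior of $I_j$, the first return time to $I$ is defined and equal to a constant $h_j\in[1/K,K]$. The rectangles of base $I_j$ and height $h_j$ cover $Y$.
\item No point of $I$ meets a cone point during the time interval $[0,1/K]$.
\item The closed curves $\gamma_j$, obtained by crossing the $j$-th rectangle vertically and closing up along $I$, generate $H_1(Y,\Z)$.
\item Every vertical orbit segment of length $K$ crosses each rectangle from bottom to top.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
The interior $\mathcal R_K$ of the set of $K$-regular surfaces satisfies $\nu(\mathcal R_K)\to1$ as $K\to\infty$.
\end{lemma}

\begin{proof}
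The sets $\mathcal R_K$ increase with $K$. As $\nu$ is invariant under rotations, $\nu$-almost every $Y$ has no vertical saddle connection, and its vertical flow is then minimal. Choose a short horizontal segment $I$, away from the cone points, whose endpoints lie on two distinct bi-infinite vertical orbits. The first return construction gives (R1) and (R2) for large $K$. The complement of $I\cup\bigcup_j\gamma_j$ is a union of discs, one for each cone point and one for each endpoint of $I$, which gives (R3). The decomposition is determined by finitely many transverse crossings, so it persists near $Y$. The same construction, applied to a segment interior to each $I_j$, bounds the time needed to reach $I_j$ uniformly near $Y$. This gives (R4).
\end{proof}

\subsection{Fourier coefficients of cohomology classes}\label{subsec:fourier}

\begin{definition}
Let $Y=AX$. A \emph{$K$-development} of $Y$ consists of a point $p_0$ and of paths $\alpha_p$ from $p_0$ to each $p\in Y$, depending continuously on $p$ on each of finitely many Borel pieces, such that:
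\begin{enumerate}[(i)]
\item each $\alpha_p$ has length at most $K$ in $Y$;
\item the map $\Phi:Y\to\R^2$ that sends $p$ to the holonomy of $\alpha_p$ in $Y$ satisfies $\Phi_*\mu\leq K\,\mathrm{Leb}$.
\end{enumerate}
Given a development, $f\in L^2(X,\mu)$ and $z\in H^1(X,\Z)$, we put
\[
\psi_z(p)=\e\Bigl(\int_{\alpha_p}z^W\Bigr),\qquad\widehat f(z)=\int f\,\overline{\psi_z}\,d\mu.
\]
\end{definition}

The letter $z$ always denotes an integral class. If $z^\perp=0$, then $\psi_z$ is the function \eqref{eq:character}. Hence
\begin{equation}\label{eq:vanish}
\widehat f(z)=0\quad\text{if }z^\perp=0\text{ and }f\perp L^2(\cT).
\end{equation}

All the surfaces in a given compact set have a $K$-development for a common $K$. To build one, take a triangulation by saddle connections of bounded length, follow edges to a chosen vertex of each triangle, and continue along a straight line. A $K$-regular surface also has a \emph{standard} $2K$-development, whose paths start at the left endpoint of $I$, run along $I$, and then go up a rectangle.

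\begin{proposition}\label{prop:fourier}
For each $K$ there is $\delta_K>0$ with the following properties. Let $Y=AX\in\cK_K$ be endowed with a $K$-development, let $f\in L^2(X,\mu)$, and let $\mathcal Z=\{z:\|z^\perp\|_Y\leq\delta_K\}$.
\begin{enumerate}[(i)]
\item We have $\sum_{z\in\mathcal Z}|\widehat f(z)|^2\leq C_K\|f\|^2$.
\item Let $\widehat f\,'$ denote the coefficients for a $K$-development of $A'X$, where $\|A'A^{-1}\|\leq\rho$. There are numbers $b(z)\geq0$ such that
\[
\Bigl||\widehat f\,'(z)|-|\widehat f(z)|\Bigr|\leq b(z)\,\|z^\perp\|_Y\quad(z\in\mathcal Z),\qquad
\sum_{z\in\mathcal Z}b(z)^2\leq C_K\,\rho^{2g+2}\|f\|^2.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By (K1), if $\delta_K$ is small, the covectors $z^W$ with $z\in\mathcal Z$ are at mutual distance at least $\delta_K$. Let $F$ be the density of $\Phi_*(f\mu)$. It is supported in the disc of radius $K$, and $\|F\|^2\leq K\|f\|^2$. The number $\widehat f(z)$ is the value at $z^W$ of the Euclidean Fourier transform $\widehat F$. Let $\beta$ be a smooth compactly supported function equal to $1$ on that disc. Then $\widehat F=\widehat F*\widehat\beta$, so
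\[
|\widehat F(z^W)|^2\leq\|\widehat\beta\|_{L^1}\int|\widehat F(w)|^2\,|\widehat\beta(z^W-w)|\,dw.
\]
By separation, $\sum_{z\in\mathcal Z}|\widehat\beta(z^W-w)|\leq C_K$ for all $w$. Plancherel's theorem gives (i).

(ii) Let $p_0'$ and $\alpha_p'$ be the data of the second development. Let $\gamma(p)$ be the homology class of the loop that follows $\alpha_{p_0'}$, then $\alpha_p'$, then $\alpha_p$ backwards. This loop has length at most $3K\rho$ in $Y$. By (K3), the level sets $E_\gamma=\{p:\gamma(p)=\gamma\}$ form a partition with at most $C_K\rho^{2g}$ elements. Since $z(\gamma)$ is an integer, $z^W(\gamma)\equiv-z^\perp(\gamma)$ modulo $1$. Thus $\psi_z'(p)$ equals $\e(-z^\perp(\gamma(p)))\,\psi_z(p)$, up to a factor of modulus one that does not depend on $p$. It follows that
\[
|\widehat f\,'(z)|=\Bigl|\sum_\gamma\e(z^\perp(\gamma))\,\widehat{f1_{E_\gamma}}(z)\Bigr|.
\]
By (K2), $|\e(z^\perp(\gamma))-1|\leq C_K\rho\|z^\perp\|_Y$. We may therefore take
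\[
b(z)=C_K\,\rho\sum_\gamma\bigl|\widehat{f1_{E_\gamma}}(z)\bigr|.
\]
The bound on $\sum b(z)^2$ follows from the Cauchy--Schwarz inequality and from (i) applied to each $f1_{E_\gamma}$.
\end{proof}

\section{Main examples}\label{sec:examples}

Before turning to the proofs, we apply Theorem \ref{thm:entropy} to billiards (Section \ref{subsec:billiards}) and to interval exchanges (Section \ref{subsec:iet}).

\subsection{Rational billiards}\label{subsec:billiards}

Consider a polygon whose angles are rational multiples of $\pi$. The phase space of its billiard splits into invariant surfaces indexed by the initial direction. Apart from finitely many directions, the billiard flow on such a surface is a directional flow on the unfolding of the polygon. Linear flows on a torus have discrete spectrum, so we obtain a dichotomy.

\begin{corollary}
In almost every direction, the billiard flow in a rational polygon has upper and lower slow entropy $0$ if the unfolding is a torus, and $1$ otherwise.
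\end{corollary}

For instance, the value is $1$ for the L-shaped table made of three unit squares, although none of its directional flows is weakly mixing.

\subsection{Interval exchanges}\label{subsec:iet}

The following statement answers \cite[Question 6.2.2]{KKW20} for both the upper and the lower slow entropy.

\begin{corollary}
Let $T$ be any interval exchange of $[0,1)$ that is not a rotation. For almost every $\alpha$, the interval exchange $x\mapsto T(x)+\alpha\bmod1$ has upper and lower slow entropy $1$ with respect to Lebesgue measure.
\end{corollary}

\begin{proof}
Glue the vertical sides of the unit square together, and glue its top to its bottom by $T$. If the resulting surface $X$ had no cone point, $T$ would be continuous on the circle, hence a rotation. So $X$ has genus at least two. The flow of the vector field $(\alpha,1)$ is the suspension, with constant roof $1$, of $T_\alpha:x\mapsto T(x+\alpha)$. This map is conjugate to the one in the statement. We take $\alpha$ such that Theorem \ref{thm:entropy} applies.

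Use the suspension coordinates $(x,t)$, and lift each finite partition $\cP$ of the base to a partition $\widetilde\cP$ that depends only on $x$. The coordinate $t$ is $\cT$-measurable, because the class of $dy$ is integral. By Remark \ref{rmk:proper}, some $\widetilde\cP$ is not $\cT$-measurable. The Hamming distances satisfy
\[
d_n\bigl((x,t),(x',t')\bigr)\leq d_n(x,x')+|t-t'|+1/n.
\]
Hence $S(\widetilde\cP,n,3\epsilon)\leq\lceil1/\epsilon\rceil\,S(\cP,n,\epsilon)$ for large $n$, and $\underline h(\cP)\geq1$. The upper bound holds for every interval exchange, since partitions into finite unions of intervals are dense and have $O(n)$ codings of length $n$.
\end{proof}

\section{From almost periods to cohomology classes}\label{sec:veech}

This section concerns a single renormalized surface. We show that a function which is nearly constant horizontally, and has one vertical almost period, has much of its Fourier mass close to $W$. The argument adapts Veech's criterion for eigenvalues \cite{Vee84} to a function with many frequencies.

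\begin{proposition}\label{prop:veech}
For all $K\geq1$ and $\delta>0$, there is $\epsilon>0$ with the following property. Let $Y=AX$ be $K$-regular and let $\|f\|=1$. Assume that:
\begin{enumerate}[(i)]
\item $\|f\circ\sigma_Y^t-f\|\leq\epsilon$ whenever $|t|\leq K$;
\item $\|f\circ\phi_Y^r-f\|\leq\epsilon$ for some $r\in[1/(2K),1/K]$.
\end{enumerate}
Then, for the standard development,
\[
\sum_{\|z^\perp\|_Y\leq\delta}|\widehat f(z)|^2\geq\frac14.
\]
\end{proposition}

\begin{proof}
We may assume that $\delta$ is small in terms of $K$. In this proof, $dx$ and $dy$ are the flat forms of $Y$, and $(x,y)$ are the coordinates of the point $\phi_Y^yx$ of a rectangle. Let $q$ be the $r$-periodic function defined by
\[
q(y)=\frac1{|I|}\int_If(\phi_Y^yx)\,dx\quad(0\leq y<r),
\]
and write $q(y)=\sum_{n\in\Z}c_n\e(ny/r)$.

By (R1) and (R2), $I\times[0,r)$ is an embedded flat rectangle. Assumption (i) and the Cauchy--Schwarz inequality give
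\[
\int_0^r\!\!\int_I|f(\phi_Y^yx)-q(y)|^2\,dx\,dy\leq\frac1{|I|}\int_{-|I|}^{|I|}\|f\circ\sigma_Y^t-f\|^2\,dt\leq2\epsilon^2.
\]
By (ii), $\|f\circ\phi_Y^{mr}-f\|\leq m\epsilon$ for every integer $m\geq0$. As $r\geq1/(2K)$, we obtain
\begin{equation}\label{eq:periodic}
\int_0^{K+1}\!\!\int_I|f(\phi_Y^yx)-q(y)|^2\,dx\,dy\leq C_K\epsilon^2.
\end{equation}
Let $T$ be the first return map to $I$, which preserves length. For $x\in I_j$ we have $f(\phi_Y^{y+h_j}x)=f(\phi_Y^yTx)$. Applying \eqref{eq:periodic} to both sides yields $\int_0^r|q(y+h_j)-q(y)|^2\,dy\leq C_K\epsilon^2$, that is,
\begin{equation}\label{eq:heights}
\sum_n|c_n|^2\,|\e(nh_j/r)-1|^2\leq C_K\epsilon^2\quad\text{for each }j.
\end{equation}

There are at most $K^2$ curves $\gamma_j$, each of length at most $2K$. On each of the finitely many models for $\cK_K$, there are thus finitely many possible lists of homology classes $(\gamma_j)$. By (R3), a fixed basis of the integral homology of the model consists of integer combinations of the $\gamma_j$ with bounded coefficients. Therefore every real class $w$ satisfies
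\[
\dist\bigl(w,H^1(X,\Z)\bigr)\leq C_K\max_j|\e(w(\gamma_j))-1|,
\]
where the distance is taken for $\|\cdot\|_Y$. We apply this to $w=(n/r)\,dy$, whose value on $\gamma_j$ is $nh_j/r$. Let $G$ be the set of $n$ for which some integral class $z_n$ lies within $\delta$ of $(n/r)\,dy$. By \eqref{eq:heights},
\begin{equation}\label{eq:badfreq}
\sum_{n\notin G}|c_n|^2\leq C_K\epsilon^2/\delta^2.
\end{equation}
For $n\in G$, the classes $z_n$ are distinct and satisfy $\|z_n^\perp\|_Y\leq\delta$. Moreover,
\[
\psi_{z_n}(x,y)=\e(ny/r)\,\e(\xi_nx+\xi_n'y)\quad\text{with }|\xi_n|,|\xi_n'|\leq\delta.
\]

All the rectangles have height at least $r$. Hence, for every square-summable sequence $(b_n)$,
\begin{equation}\label{eq:riesz}
\frac12\sum_n|b_n|^2\leq\Bigl\|\sum_nb_n\e(ny/r)\Bigr\|_{L^2(Y)}^2\leq2\sum_n|b_n|^2.
\end{equation}
By \eqref{eq:periodic} and \eqref{eq:riesz}, $(\sum|c_n|^2)^{1/2}\leq3/2$ if $\epsilon$ is small. Let $F=\sum_{n\in G}c_n\psi_{z_n}$. Expand $\e(\xi_nx+\xi_n'y)$ in powers of $x$ and $y$, which are bounded by $K$, and apply \eqref{eq:riesz} to the coefficient of each monomial. This shows that the series defining $F$ converges in $L^2$, and that
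\[
\Bigl\|F-\sum_{n\in G}c_n\e(ny/r)\Bigr\|\leq3\,(e^{4\pi K\delta}-1).
\]
Together with \eqref{eq:periodic} and \eqref{eq:badfreq}, this gives $\|f-F\|\leq C_K(\delta+\epsilon/\delta)$. The right-hand side is at most $1/4$ if $\delta$, and then $\epsilon$, are small. Finally,
\[
\frac34\leq|\langle f,F\rangle|\leq\frac32\Bigl(\sum_{n\in G}|\widehat f(z_n)|^2\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\section{Slow entropy in almost every direction}\label{sec:proofs}

We now prove the main theorems, using Notation \ref{not:flow}. Section \ref{subsec:drift} shows that the concentration found in Proposition \ref{prop:veech} is rare. Theorem \ref{thm:periods} follows in Section \ref{subsec:periods}, and Theorem \ref{thm:entropy} in Section \ref{subsec:entropy}.

\subsection{The Fourier mass near the tautological plane}\label{subsec:drift}

For $Y=AX\in\cK_K$, let
\[
M(f,Y,K,\delta)=\sup\sum_{\|z^\perp\|_Y\leq\delta}|\widehat f(z)|^2,
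\]
where the supremum runs over the $K$-developments of $Y$. We set this quantity to $0$ if $Y\notin\cK_K$ or if $Y$ has no $K$-development.

\begin{proposition}\label{prop:drift}
For almost every $s$, the following holds for all $f\perp L^2(\cT)$, $K\geq1$ and $\kappa>0$. The upper density of
\[
\{n\geq0:\ M(f,X_n,K,\delta)\geq\kappa\}
\]
tends to $0$ as $\delta\to0$.
\end{proposition}

The proof uses a drift function, in the spirit of Eskin and Margulis \cite{EM04}. Here the function is the logarithmic proximity of a class to $W$, weighted by the Fourier mass of that class.

\begin{proof}
By Proposition \ref{prop:fourier}(i), for $\delta\leq\delta_K$ the map $f\mapsto M(f,Y,K,\delta)^{1/2}$ is a seminorm bounded by $C_K\|f\|$. By separability, it is enough to prove the statement for almost every $s$ when $f$ is fixed and $\|f\|=1$.

\smallskip
\emph{Step 1: the weights.} Let $\cN$ be an open neighbourhood of $X$ with compact closure in $\cM^\circ$. Then $\nu(\cN)>0$. Let $\cK$ be the compact set $\bigcup_{|r|\leq1}u_r\overline\cN$. Fix $K_0$ such that $\cK\subset\cK_{K_0}$ and the surfaces $AX\in\cK$ have $K_0$-developments. The bundle $V$ is flat and rational, so over $\cK$ the integral classes outside $V$ stay at a definite distance from $V$. Since $W\subset V$, we can fix $\delta_0\leq\min(1,\delta_{K_0})$ such that
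\begin{equation}\label{eq:inV}
Y=AX\in\cK\ \text{ and }\ \|z^\perp\|_Y\leq\delta_0\quad\Longrightarrow\quad z^\perp\in V.
\end{equation}
Below, $C$ denotes a constant that depends only on these choices and on $\lambda$.

Let $L$ be an integer such that $\ell=L\log2\geq4/\lambda$. Put
\[
s_k=4^{-kL}\lfloor4^{kL}s\rfloor,\qquad Y_k=a_{k\ell}u_{s_k}X.
\]
We view $s$ as uniformly distributed on $[0,1)$, and let $\cF_k$ be the finite $\sigma$-algebra generated by $s_k$. We have
\begin{equation}\label{eq:rounding}
a_{k\ell}u_sX=u_{r_k}Y_k,\qquad r_k=4^{kL}(s-s_k),
\end{equation}
and $r_k$ is uniform on $[0,1)$ conditionally on $\cF_k$. The surface $Y_{k+1}$ is the image of $Y_k$ under a matrix $a_\ell u_r$ with $0\leq r<1$, whose norm is at most $e^{2\ell}$.

Call $k$ a \emph{visit} if $Y_k\in\cK$. Since $Y_0=X$, there is a last visit $j(k)\leq k$. By \eqref{eq:rounding} and Lemma \ref{lem:generic}, for almost every $s$:
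\begin{enumerate}[(a)]
\item the set of $k$ such that $Y_k$ is not $\ell$-expanding has upper density at most $1-\nu(\cO_\ell)$;
\item the set of $k$ such that $k-j(k)>J$ has upper density at most $1-\nu\bigl(\bigcup_{i=0}^Ja_{i\ell}\cN\bigr)$, which tends to $0$ as $J\to\infty$ by ergodicity.
\end{enumerate}

For each pair $(j,s_j)$ that gives a visit, fix a $K_0$-development of $Y_j$, with coefficients $\widehat f_j$. Define
\[
m_k(z)=\begin{cases}|\widehat f_{j(k)}(z)|^2&\text{if }\|z^\perp\|_{Y_{j(k)}}\leq\delta_0,\\0&\text{otherwise.}\end{cases}
\]
These weights are $\cF_k$-measurable and change only at visits. By Proposition \ref{prop:fourier}(i),
\begin{equation}\label{eq:totalmass}
\sum_zm_k(z)\leq C.
\end{equation}
In view of \eqref{eq:vanish}, we restrict all sums to classes with $z^\perp\neq0$. For these, put
\[
x_k(z)=-\log\|z^\perp\|_{Y_k}.
\]
By \eqref{eq:lipschitz}, $|x_{k+1}(z)-x_k(z)|\leq2\ell$.

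Let $\tau\geq1$ be an integer with $e^{-\tau/2}\leq\delta_0$. Let $\chi$ be the $C^1$ function that vanishes on $(-\infty,\tau]$, whose derivative increases linearly from $0$ to $1$ on $[\tau,2\tau]$ and equals $1$ afterwards. Define
\[
D_k=\sum_{x_k(z)\geq2\tau}m_k(z),\qquad
\Delta_k=\sum_zm_k(z)\bigl(\chi(x_k(z))-\chi(x_{k+1}(z))\bigr).
\]
The variable $\Delta_k$ is $\cF_{k+1}$-measurable, and $|\Delta_k|\leq C\ell$. We bound its averages from below and from above.

\smallskip
\emph{Step 2: the lower bound.} Suppose that $Y_k$ is $\ell$-expanding and that $m_k(z)>0$. Then $z^\perp\in V$ by \eqref{eq:inV}. By \eqref{eq:rounding}, $a_\ell u_{r_k}Y_k=u_{r_{k+1}}Y_{k+1}$, and $\|u_{r_{k+1}}\|\leq e$. Hence
\[
\mathbb E[x_k(z)-x_{k+1}(z)\mid\cF_k]\geq\frac{\lambda\ell}2-1\geq\frac{\lambda\ell}4.
\]
As $\chi'$ is $1/\tau$-Lipschitz,
\[
\chi(x_k)-\chi(x_{k+1})\geq\chi'(x_k)(x_k-x_{k+1})-2\ell^2/\tau.
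\]
Using \eqref{eq:totalmass}, we obtain for every $k$
\[
\mathbb E[\Delta_k\mid\cF_k]\geq\frac{\lambda\ell}4D_k-\frac{C\ell^2}\tau-C\ell\,1_{\{Y_k\text{ is not }\ell\text{-expanding}\}}.
\]
The strong law for bounded martingale differences and (a) show that, for almost every $s$,
\begin{equation}\label{eq:lower}
\limsup_{N\to\infty}\frac1N\sum_{k<N}D_k\leq C\bigl(1-\nu(\cO_\ell)\bigr)+\frac{C\ell}\tau+\frac4{\lambda\ell}\limsup_{N\to\infty}\frac1N\sum_{k<N}\Delta_k.
\end{equation}

\smallskip
\emph{Step 3: the upper bound.} We claim that, for fixed $\ell$ and almost every $s$,
\begin{equation}\label{eq:upper}
\limsup_{\tau\to\infty}\ \limsup_{N\to\infty}\frac1N\sum_{k<N}\Delta_k\leq0.
\end{equation}

We first set aside the classes that start extremely close to $W$. Let
\[
\mathcal Z_N=\{z:\ x_0(z)\leq2(g+2)\ell N\}.
\]
Apply Proposition \ref{prop:fourier}(ii) to $Y_0$ and $Y_{j(k)}$, with $\rho=e^{2\ell N}$. For large $N$ and all $k<N$, it gives
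\[
\sum_{z\notin\mathcal Z_N}m_k(z)\leq2\sum_{z\notin\mathcal Z_N}m_0(z)+Ce^{-4\ell N}.
\]
The right-hand side tends to $0$ by \eqref{eq:totalmass}. So these classes contribute $o(N)$ to $\sum_{k<N}\Delta_k$.

On $\mathcal Z_N$ the functions $\chi(x_k)$, $k\leq N$, are bounded, and we sum by parts in $k$. The final boundary term is nonpositive. The initial one is $\sum_{z\in\mathcal Z_N}m_0(z)\chi(x_0(z))$, which is $o(N)$ by dominated convergence. Therefore
\begin{equation}\label{eq:parts}
\sum_{k<N}\Delta_k\leq o(N)+\sum_{0<k<N}U_k,\qquad
U_k=\sum_z\bigl(m_k(z)-m_{k-1}(z)\bigr)_+\,\chi(x_k(z)).
\end{equation}

The term $U_k$ vanishes unless $k$ is a visit. Let $k$ be a visit, let $j$ be the previous one, and put
\[
\rho=e^{2\ell(k-j)},\qquad x^*=\max\{\tau,\ (4g+4)\log\rho\}.
\]
If $x_k(z)\geq x^*$, then both $\|z^\perp\|_{Y_k}$ and $\|z^\perp\|_{Y_j}$ are at most $\rho e^{-x^*}\leq e^{-\tau/2}\leq\delta_0$. Proposition \ref{prop:fourier}(ii), applied to $Y_k$ and $Y_j$, then gives
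\[
|m_k(z)-m_j(z)|\leq\bigl(m_k(z)^{1/2}+m_j(z)^{1/2}\bigr)\,b(z)\,e^{-x_k(z)}.
\]
We have $\chi(x)e^{-x}\leq e^{-x/2}$ for $x\geq0$. By the Cauchy--Schwarz inequality, these classes contribute to $U_k$ at most
\[
C\rho^{g+1}e^{-x^*/2}\leq Ce^{-x^*/4}\leq Ce^{-\tau/4}.
\]
For the other classes, $\chi(x_k(z))\leq x^*-\tau$. By \eqref{eq:totalmass}, it follows that
\[
U_k\leq Ce^{-\tau/4}+C\ell\,(k-j)\,1_{\{8(g+1)\ell(k-j)>\tau\}}.
\]
If $k-j\geq2J+2$, at least half of the integers $k'\in[j,k)$ satisfy $k'-j(k')>J$. So, by (b), the upper limit of the averages of the last term tends to $0$ as $\tau\to\infty$. With \eqref{eq:parts}, this proves \eqref{eq:upper}.

There are only countably many pairs $(L,\tau)$. By \eqref{eq:lower} and \eqref{eq:upper}, almost every $s$ thus satisfies, for all large $L$,
\begin{equation}\label{eq:deep}
\limsup_{\tau\to\infty}\ \limsup_{N\to\infty}\frac1N\sum_{k<N}D_k\leq C\bigl(1-\nu(\cO_\ell)\bigr).
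\end{equation}

\smallskip
\emph{Step 4: back to the surfaces $X_n$.} We may assume that $K\geq K_0$. Fix $L$, $\tau$ and $J$, and put $\rho=e^{2\ell(J+1)}$. Let $n\geq0$ and $k=\lfloor n/L\rfloor$, and suppose that $k-j(k)\leq J$. Then $Y_k$ and $Y_{j(k)}$ are images of $X_n$ under matrices of norm at most $\rho$. If $\rho\delta\leq e^{-2\tau}$, every class with $\|z^\perp\|_{X_n}\leq\delta$ satisfies $x_k(z)\geq2\tau$ and $\|z^\perp\|_{Y_{j(k)}}\leq\delta_0$. If moreover $\delta\leq\delta_K$, Proposition \ref{prop:fourier}(ii) gives
\[
M(f,X_n,K,\delta)^{1/2}\leq D_k^{1/2}+C_K\rho^{g+1}\delta.
\]
For small $\delta$, the inequality $M(f,X_n,K,\delta)\geq\kappa$ therefore implies that $D_k\geq\kappa/4$ or that $k-j(k)>J$. Let $\delta\to0$, and then let $J,\tau\to\infty$. By (b) and \eqref{eq:deep}, the limit of the upper densities in the statement is at most $4C(1-\nu(\cO_\ell))/\kappa$. This tends to $0$ as $L\to\infty$ by Proposition \ref{prop:expanding}.
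\end{proof}

\subsection{Sparseness of almost periods}\label{subsec:periods}

\begin{proof}[Proof of Theorem \ref{thm:periods}]
Let $s$ satisfy Lemma \ref{lem:generic} and Proposition \ref{prop:drift}. The orthogonal projection onto $L^2(\cT)^\perp$ commutes with the flow, and applying it to $f$ can only enlarge $\Per(f,\epsilon)$. So we may assume that $f\perp L^2(\cT)$ and $\|f\|=1$.

By Lemma \ref{lem:regular}, there is $K=2^m$ such that $\nu(\mathcal R_K)>1-\eta/3$. By Proposition \ref{prop:drift}, there is $\delta>0$ such that the set of $n$ with $M(f,X_n,2K,\delta)\geq1/4$ has upper density less than $\eta/3$. Choose $\epsilon$ such that Proposition \ref{prop:veech} holds for $K$ and $\delta$ with $2\epsilon$ in place of $\epsilon$.

Call $n$ \emph{bad} if $\Per(f,2\epsilon)$ meets $(2^{n-1},2^n]$. In that case, assumption (ii) of Proposition \ref{prop:veech} holds on $X_{n+m}$. Assumption (i) holds for all large $n$, because the horizontal flow of $X$ acts continuously on $L^2$. So, for a large bad $n$, either $X_{n+m}\notin\mathcal R_K$ or $M(f,X_{n+m},2K,\delta)\geq1/4$. The bad integers therefore have upper density at most $2\eta/3$.

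Let $v_n$ be the supremum of $|\Per(f,\epsilon)\cap J|$ over the intervals $J$ of length $2^n$. Then $v_0\leq1$ and $v_n\leq2v_{n-1}$. The distance between two elements of $\Per(f,\epsilon)$ belongs to $\Per(f,2\epsilon)$. Hence, if $n$ is not bad, each set $\Per(f,\epsilon)\cap J$ has diameter at most $2^{n-1}$, and $v_n\leq v_{n-1}$. It follows that $v_n\leq2^{3\eta n/4}$ for large $n$, which proves the theorem.
\end{proof}

\subsection{Counting Hamming balls}\label{subsec:entropy}

We treat the upper and the lower limit in two propositions. In both, $s$ is such that Lemma \ref{lem:generic} and Theorem \ref{thm:periods} apply and the flow is ergodic. The last condition holds for almost every $s$ by \cite{KMS86}. The first proposition is standard.

\begin{proposition}\label{prop:limsup}
For every finite measurable partition $\cP$ and every $\epsilon>0$, we have $S(\cP,R,\epsilon)=O(R)$ as $R\to\infty$.
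\end{proposition}

\begin{proof}
Choose continuous functions $F_P$, $P\in\cP$, such that $\sum_P|1_P-F_P|$ has integral less than $\epsilon/4$. Let $G_R$ be the set of points at which the time average of this sum over $[0,R]$ is at most $\epsilon/4$. By ergodicity, $\mu(G_R)\to1$.

Fix a decomposition of $u_sX$ into rectangles over a horizontal segment $I$. Cut $I$ into $O(R)$ intervals, on each of which the orbits cross the same rectangles up to time $2R$. Cut further, and cut the heights too, so as to divide $X$ into $O(R)$ small cells. Orbits starting in one cell remain uniformly close during $[0,R]$. If the cells are small enough in terms of the $F_P$ and of $\epsilon$, two points of $G_R$ in the same cell are at Hamming distance less than $\epsilon$.
\end{proof}

\begin{proposition}\label{prop:liminf}
Let $\cP$ be a finite measurable partition that is not $\cT$-measurable, and let $0<\eta<1$. For every small enough $\epsilon>0$,
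\[
S(\cP,R,\epsilon)\geq\tfrac14R^{(1-\eta)^2}\quad\text{for all large }R.
\]
\end{proposition}

\begin{proof}
Fix an atom $P\notin\cT$, and fix $K$ such that $\nu(\mathcal R_K)>0$. Let $F:X\to[0,1]$ be continuous with $\int|1_P-F|\,d\mu<\epsilon$. Let $G_R$ be the set of points at which the time average of $|1_P-F|$ over $[0,R]$ is at most $\epsilon$, so that $\mu(G_R)\to1$. Put $R'=R^{1-\eta}$, and let $B$ be a $d_R$-ball of radius $\epsilon$.

We first show that, for $R$ large independently of $B$,
\begin{equation}\label{eq:global}
p,\ \phi^rp\in B\cap G_R\ \text{ and }\ 0\leq r\leq R'\quad\Longrightarrow\quad\|1_P\circ\phi^r-1_P\|^2\leq11K^2\epsilon.
\end{equation}
For such $p$ and $r$, the function $Q=|F\circ\phi^r-F|$ satisfies
\begin{equation}\label{eq:alongorbit}
\int_0^RQ(\phi^tp)\,dt\leq4\epsilon R.
\end{equation}
The sequence $(X_n)$ equidistributes, so the ratio of its consecutive times of visit to $\mathcal R_K$ tends to $1$. For large $R$, there is thus an $n$ such that $X_n$ is $K$-regular and
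\[
R^{1-\eta/2}\leq2^n\leq R/(2K).
\]
Seen on $X$, the rectangles of $X_n$ have width at most $K2^{-n}$, and the flow crosses each of them in time at most $K2^n$. Let $q_j$ be the infimum of the integral of $Q$ over a crossing of the $j$-th rectangle. Since $F$ is uniformly continuous and $r\leq R'=o(2^n)$, the integrals over two crossings of the same rectangle differ by $o(2^n)$, uniformly in $r$. Hence
\[
\int Q\,d\mu\leq K2^{-n}\sum_jq_j+o(1).
\]
On the other hand, by (R4), the orbit of $p$ crosses each rectangle at least $R/(2K2^n)$ times during $[0,R]$. So \eqref{eq:alongorbit} gives $\sum_jq_j\leq8K2^n\epsilon$. We obtain
\[
\|1_P\circ\phi^r-1_P\|^2\leq2\epsilon+\int Q\,d\mu\leq2\epsilon+8K^2\epsilon+o(1),
\]
which proves \eqref{eq:global}.

Now take $\epsilon<1/4$ so small that Theorem \ref{thm:periods} applies to $\Per(1_P,K\sqrt{11\epsilon})$ with exponent $\eta$. For any point $p$, the distance between two times $t\in[0,R']$ with $\phi^tp\in B\cap G_R$ belongs to this set of almost periods, by \eqref{eq:global}. These times therefore have measure at most $2(R')^\eta$. Integrating over $p$ gives
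\[
\mu(B\cap G_R)\leq2(R')^{\eta-1}=2R^{-(1-\eta)^2}.
\]
For large $R$, a union of balls of measure greater than $1-\epsilon$ meets $G_R$ in a set of measure at least $1/2$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Proposition \ref{prop:limsup} gives $\overline h(\cP)\leq1$ for every $\cP$. Letting $\eta\to0$ in Proposition \ref{prop:liminf} gives $\underline h(\cP)\geq1$ when $\cP$ is not $\cT$-measurable. Such partitions exist by Remark \ref{rmk:proper}.
\end{proof}

\section{Final remarks and open questions}\label{sec:final}

Theorem \ref{thm:entropy} does not extend to all ergodic directions. Some ergodic exchanges of three intervals have discrete spectrum \cite{FHZ04}, and the construction of Section \ref{subsec:iet} turns them into flows of slow entropy $0$ in genus two. One may ask which values between $0$ and $1$ occur on a given surface, and what the Hausdorff dimensions of the corresponding sets of directions are.

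Our argument uses equidistribution in $\cM$ without a rate. As a result, it does not say how $\epsilon$ depends on $\eta$ in Theorem \ref{thm:periods}, and it does not estimate the ratio $R/S(\cP,R,\epsilon)$ beyond its exponent.

Finally, the proof depends on renormalization, which is not available for polygons with irrational angles. It gives no information on the slow entropy of their billiard flows.

\end{document}
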